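# Tensor products of Kirillov–Reshetikhin crystals as PBW crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We realize every tensor product of Kirillov–Reshetikhin crystals, in every affine type and at arbitrary nodes, as an explicit subset of a PBW crystal. The subset is cut out by bounds on the statistics $\varepsilon_i^*$ along translations, and the $0$-arrows are given by a piecewise-linear wall-crossing rule. The case of one factor at a special node is a theorem of Jang and Scrimshaw. In our model every combinatorial $R$-matrix is the identity. We also obtain the virtual crystal conjecture of Okado, Schilling and Shimozono in all types.

## 1. Introduction

The Kirillov–Reshetikhin (KR) modules $W^{r,s}$ of a quantum affine algebra were conjectured in [HKOTT] to have crystals $B^{r,s}$. Crystal pseudobases have been constructed in the nonexceptional types and at many exceptional nodes [KMN, OS, Nao18, BS, NS]. Most combinatorial models, such as those of [FOS], depend on the type. The uniform model of [LNSSS] covers tensor products in which every factor has $s=1$.

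Building on [Kwo, JK, Jan], Jang and Scrimshaw [JS] gave a uniform model of $B^{r,s}$ for all $s$ when $r$ is special, that is, conjugate to $0$ under a diagram automorphism. Their model is the subset $\varepsilon_r^*\le s$ of a finite type PBW crystal, and $e_0$ raises one Lusztig coordinate. Okado [Oka26] has since obtained polytope models at cominuscule nodes from geometric crystals. Both papers concern a single, classically irreducible KR crystal.

Our main result (Theorem 5.2) removes both restrictions. Consider any product $B^{r_1,m_1}\otimes\cdots\otimes B^{r_N,m_N}$, and let $\xi^{(i)}$ be the partition formed by the $m_j$ with $r_j=i$. Let $\mathbf B_+\subset B(\infty)$ be the affine PBW crystal supported on the real roots with positive classical part. We identify the product with
$$
\mathbf B^\xi=\{x\in\mathbf B_+\mid \varepsilon_i^*(x\cdot t_i^k)\le \xi^{(i)}_{k+1}+\xi^{(i)}_{k+2}+\cdots\ \text{ for all } i\in I_0,\ k\ge0\}.
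\tag{1.1}
$$
Here $x\cdot t_i^k$ is obtained by deleting the Lusztig coordinates belonging to the $k$-th power of the $i$-th fundamental translation. The classical arrows are those of $B(\infty)$. The $0$-arrows are also those of $B(\infty)$, after the Lusztig datum has been moved to another Weyl chamber. Each wall is crossed by an explicit involution from type $A_1^{(1)}$.

For the proof, we attach to each element of the product one Lusztig datum for each Weyl chamber, and we compare adjacent chambers. This is modeled on the description of affine Mirković–Vilonen (MV) polytopes by their $2$-faces [BKT]. It embeds the product in $\mathbf B^\xi$. We prove surjectivity in simply-laced types by a count with Demazure crystals, in the spirit of [FL, Nao12], and then fold. Type $A_{2n}^{(2)}$ is treated separately, using [Oka13].

The construction also gives a formula for the local energy, a characterization of $B^{r,s}$ by its weights, and the virtual crystal conjecture of [OSS], which was known in nonexceptional types [Oka13]. So that no hypothesis is needed at the remaining exceptional nodes, we include a proof that $W^{r,s}$ has a connected crystal pseudobase.

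Sections 2 and 3 fix notation and collect facts on crystals. Section 4 develops wall crossing. Section 5 states and proves the main theorem, and Section 6 gives its consequences. Section 7 constructs the pseudobases.

## 2. Affine root systems

Let $\hat{\mathfrak g}$ be an affine Lie algebra with index set $I=I_0\sqcup\{0\}$, weight lattice $\hat P$, null root $\delta$ and Weyl group $\hat W$. Until Section 5.5 we assume that it is not of type $A_{2n}^{(2)}$. Let $\Phi$, $W$, $P$, $Q^+$ and $\varpi_i$ denote the classical root system, Weyl group, weight lattice, positive root cone and fundamental weights. We identify $P$ with the level zero weights modulo $\delta$. We write $\mathbb N=\mathbb Z_{\ge0}$ and $\zeta_i=\langle\zeta,\alpha_i^\vee\rangle$.

The real roots are $\beta=\alpha+kd_\alpha\delta$ with $\alpha\in\Phi$ and $k\in\mathbb Z$, for certain $d_\alpha\in\{1,2,3\}$. We say that $\beta$ *lies over* $\bar\beta=\alpha$, and we put $\Theta=-\bar\alpha_0$.

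For a reduced word $\mathbf i=(i_1,\dots,i_\ell)$ of $w$, put
$$
w_k=s_{i_1}\cdots s_{i_k},\qquad \beta_k=w_{k-1}\alpha_{i_k},\qquad N(w)=\{\beta_1,\dots,\beta_\ell\}.
$$
We write $w\le w'$ if $N(w)\subseteq N(w')$. Equivalently, a reduced word of $w$ extends to one of $w'$.

A *chamber* is a positive system $C=y\Phi^+$ with $y\in W$. Its simple root $y\alpha_i$ has *type* $i$, and for dominant $\lambda$ we put $\lambda_C=y\lambda$.

Let $X=C\setminus\Sigma$, where $\Sigma$ is a possibly empty set of mutually orthogonal simple roots of $C$. Let $\hat W_X$ be the set of $w$ such that $N(w)$ lies over $X$. Every finite set of positive roots over $X$ is contained in $N(t)$ for some translation $t\in\hat W_X$. In particular $\hat W_X$ is directed. Moreover, for $w\in\hat W_C$,
$$
\{w'\in\hat W_C\mid w'\ge w\}=w\,\hat W_{w^{-1}C},\quad\text{with lengths adding.}\tag{2.1}
$$

For $i\in I_0$, let $t_i$ be the translation in the extended affine Weyl group with $t_i\alpha_j=\alpha_j+\delta_{ij}d_{\alpha_i}\delta$ for $j\in I_0$. The $t_i$ commute, their lengths add, and $N(t_i)$ lies over $\Phi^+$.

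## 3. Background on crystals

### 3.1. Regular crystals

A crystal is *regular* if it is seminormal and its restriction to every rank two subdiagram of finite type is a sum of highest weight crystals. We write $b\equiv b'$ if an isomorphism of connected components, with weights taken modulo $\delta$, sends $b$ to $b'$. We use Kashiwara's tensor convention, which is opposite to that of [JS]. Thus, with $a_+=\max(a,0)$,
$$
\begin{aligned}
\varepsilon_i(b\otimes b')&=\varepsilon_i(b)+(\varepsilon_i(b')-\varphi_i(b))_+,\\
f_i^{\max}(b\otimes b')&=f_i^{(\varphi_i(b)-\varepsilon_i(b'))_+}b\otimes f_i^{\max}b'.
\end{aligned}\tag{3.1}
$$

In a regular crystal put $b\cdot w=f_{i_\ell}^{\max}\cdots f_{i_1}^{\max}b$. This does not depend on the reduced word, since both sides of a braid relation lead to the lowest element of a rank two component. The *$\mathbf i$-datum* of $b$ is the sequence $c_k=\varepsilon_{i_k}(b\cdot w_{k-1})$. By induction on $\ell$,
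$$
w\,\mathrm{wt}(b\cdot w)=\mathrm{wt}(b)+\textstyle\sum_k c_k\beta_k.\tag{3.2}
$$

### 3.2. PBW crystals

For $x\in B(\infty)$, the Saito reflection is
$$
x\cdot s_i=f_i^{\varphi_i^*(x_0)}e_i^{*\max}x_0,\qquad\text{where } x_0=e_i^{\max}x.
$$
It satisfies $\varepsilon_i^*(x\cdot s_i)=0$. We use the following facts from [Lus, Sai]; see also [Kim, Sec. 4].

- The PBW monomials for $\mathbf i$ give a subset $\mathbf B(w)\subset B(\infty)$ that depends only on $w$. It is parameterized by the Lusztig data $(c_k)\in\mathbb N^\ell$, and $\mathrm{wt}=-\sum c_k\beta_k$. Extending the word appends zeros.
- A braid move changes only the coordinates involved, by the transition map of the rank two subdiagram.
- We have $\varepsilon_{i_1}(x)=c_1$, and $e_{i_1},f_{i_1}$ change only $c_1$. Deleting $c_1$ gives the Lusztig datum of $x\cdot s_{i_1}$.

In particular $\varepsilon_i^*=0$ on $\mathbf B(w)$ if $\alpha_i\notin N(w)$.

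Put $\mathbf B_X=\bigcup_{w\in\hat W_X}\mathbf B(w)$ and $\mathbf B_+=\mathbf B_{\Phi^+}$. For $x\in\mathbf B_C$ and $w\in\hat W_C$, the element $x\cdot w$ is obtained by deleting the coordinates along $w$, and it is independent of the word. For a diagram automorphism $\tau$ we put $x\cdot(w\tau)=\tau^{-1}(x\cdot w)$. Then each $t_i$ acts on $\mathbf B_+$.

### 3.3. The modified quantum group

By [Kas94], the crystal $\bigsqcup_{\zeta\in\hat P}B(\infty)\otimes T_\zeta\otimes B(-\infty)$ is regular. It has a second regular structure, the star structure, whose operators are strict morphisms for the first. Write $[x,\zeta]=x\otimes t_\zeta\otimes u_{-\infty}$. This element has star weight $-\zeta$, and
$$
\varphi_i^*[x,\zeta]=(\varepsilon_i^*(x)-\zeta_i)_+.
$$
For dominant $\Lambda$, the strict embedding $T_{-\Lambda}\otimes B(-\infty)\to B(-\infty)\otimes B(-\Lambda)$ gives
$$
[x,\zeta-\Lambda]\equiv[x,\zeta]\otimes u_{-\Lambda}.\tag{3.3}
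$$

Put $\mu_{\mathbf i}(\beta_k)=\varepsilon_{i_k}^*(x\cdot w_{k-1})$. We call $(x,\zeta)$ *good along* $\mathbf i$ if $\mu_{\mathbf i}(\beta)\le\langle\zeta,\beta^\vee\rangle$ for all $\beta\in N(w)$. The next lemma is a form of Kashiwara's computation of the star Weyl group action $S_i^*$.

**Lemma 3.1.**

1. *If $(x,\zeta)$ is good along $\mathbf i$, then the $\mathbf i$-datum of $[x,\zeta]$ is $(\varepsilon_{i_k}(x\cdot w_{k-1}))_k$, and $[x,\zeta]\cdot w\equiv[x\cdot w,w^{-1}\zeta]$.*
2. *Let $\mathbf i$ be a reduced word of the longest element of a finite group $\langle s_i,s_j\rangle$. Then $(x,\zeta)$ is good along $\mathbf i$ if and only if $\varepsilon_i^*(x)\le\zeta_i$ and $\varepsilon_j^*(x)\le\zeta_j$.*

*Proof.* Write $x=f_i^af_i^{*b}z$ with $a=\varepsilon_i(x)$ and $\varepsilon_i(z)=\varepsilon_i^*(z)=0$. Put $h=\varphi_i(z)\ge b$. The Kashiwara embedding gives
$$
\varepsilon_i^*(x)=\max(b,a+2b-h),\qquad x\cdot s_i=f_i^{h-b}z.
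$$
Suppose $\varepsilon_i^*(x)\le\zeta_i$. Then $\varphi_i(x\otimes t_\zeta)=\zeta_i+h-a-2b\ge0$. Hence $\varepsilon_i[x,\zeta]=a$ and
$$
f_i^{\max}[x,\zeta]=[f_i^{\zeta_i+h-2b}f_i^{*b}z,\zeta]=[f_i^{*\zeta_i}(x\cdot s_i),\zeta].
$$
The operator $S_i^*=e_i^{*\zeta_i}$ sends this element to $[x\cdot s_i,s_i\zeta]$. Iterating proves (1).

Since $\varphi_i^*$ is constant on ordinary components, the same computation shows that goodness is equivalent to
$$
\varphi^*_{i_k}(S^*_{i_{k-1}}\cdots S^*_{i_1}[x,\zeta])=0\quad\text{for all }k.
$$
In case (2), this says that $[x,\zeta]$ is the lowest element of its star $\{i,j\}$-component. ∎

### 3.4. Lusztig data in regular crystals

In finite type the next statement is known; see [MG, Kam].

**Lemma 3.2.** *For $b$ in a regular crystal, the $\mathbf i$-data of $b$ for all reduced words of $w$ are the Lusztig data of a single element of $\mathbf B(w)$.*

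*Proof.* It suffices to check one braid move, so we may take $b\in B(\nu)$ in finite rank two. Then $b\equiv[x,\nu]$ for some $x$ with $\varepsilon_i^*(x)\le\nu_i$ at both nodes. By Lemma 3.1, the two data of $b$ are the two Lusztig data of $x$. ∎

Let $B$ be a finite regular crystal with weights in $P$, and let $b\in B$. By (3.2), $\sum c_k\bar\beta_k$ is bounded for $w\in\hat W_C$, and all $\bar\beta_k$ lie in $C$. So the elements in Lemma 3.2 stabilize to an element $\pi_C(b)\in\mathbf B_C$. We write $\pi=\pi_{\Phi^+}$. Using a word that begins with $i$, we get
$$
\varepsilon_i(\pi_C(b))=\varepsilon_i(b),\qquad \pi_C(e_ib)=e_i\pi_C(b)\qquad\text{if }\bar\alpha_i\in C.\tag{3.4}
$$

## 4. Wall crossing

### 4.1. Bodies and faces

Let $\mathcal S$ be the set of finitely supported sequences $(c_0,c_1,\dots)$ in $\mathbb N$. Let $C$ and $\Sigma$ be as in Section 2, and let $x\in\mathbf B_C$. Fix a bound $h$ for the height of $-\mathrm{wt}(x)$. Call $w\in\hat W_X$ *large* if $N(w)$ contains every positive root over $X$ of height at most $h$.

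Choose a large $w\in\hat W_{C\setminus\Sigma}$, and extend a reduced word of $w$ to one of a large $w'\in\hat W_C$. The first $\ell(w)$ coordinates of $x$ define its *body* $x^\circ\in\mathbf B_{C\setminus\Sigma}$. The other coordinates vanish except at roots over $\Sigma$. For $\alpha\in\Sigma$, the *face* $x^\alpha\in\mathcal S$ lists the coordinates at the positive roots over $\alpha$, in order of height.

**Lemma 4.1.** *The body and the faces do not depend on the choices, and they give a bijection $\mathbf B_C\to\mathbf B_{C\setminus\Sigma}\times\mathcal S^\Sigma$.*

*Proof.* A braid move after $w$ involves a finite rank two root system, which contains at most one root over each $\alpha\in\Sigma$. These roots are linearly independent and the move preserves the weight, so it preserves their coordinates. Enlarging $w$ or $w'$ only inserts zeros, and any two choices have a common enlargement. For each $h$, bijectivity follows from the PBW parameterization along one word. ∎

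Take a word that also passes through a large element of $\hat W_{C\setminus\{\alpha\}}$. It shows that $x^\alpha$ does not depend on $\Sigma\ni\alpha$. It also shows that the body for $\{\alpha\}$ determines the body for $\Sigma$ and the faces at $\Sigma\setminus\{\alpha\}$.

For $x\in\mathbf B_+$, the face $x^{\alpha_j}$ is read from $x\cdot\prod_{i\ne j}t_i^M$ with $M\gg0$. Since the translations commute,
$$
(x\cdot t_i)^{\alpha_j}=x^{\alpha_j}\quad(j\ne i),\qquad (x\cdot t_i)^{\alpha_i}=(x^{\alpha_i}_1,x^{\alpha_i}_2,\dots).\tag{4.1}
$$

For $c\in\mathcal S$ and $0\le k<j$, put
$$
L_{k,j}(c)=(j-k)c_{j-1}+(j-k+1)c_j+2\sum_{l>j}c_l,\qquad \phi_k(c)=\max_{j>k}L_{k,j}(c).
$$
These linear forms also describe the bases of $\mathfrak{sl}_2$ fusion products in [CV]. In rank two the following formula goes back to [BDKT].

**Proposition 4.2.** *For $x\in\mathbf B_+$ and $i\in I_0$, we have $\varepsilon_i^*(x\cdot t_i^k)=\phi_k(x^{\alpha_i})$.*

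*Proof.* By (4.1) we may assume $k=0$. The PBW data of $x$ for all convex orders are the edge data of its affine MV polytope [MT18]. The $2$-faces of this polytope parallel to $\delta$ are rank two affine MV polygons [BKT, TW, MT14].

Put $\alpha=\alpha_i$ and $\alpha'=d_\alpha\delta-\alpha$. Consider the polygon of type $A_1^{(1)}$ with simple roots $\alpha,\alpha'$ that is reached after the body of $x$. One side consists of the edges $a_g(g\alpha+(g-1)\alpha')$ for $g\ge1$, where $a_g=x^\alpha_{g-1}$. It ends at the last vertex of the polytope. So the other side ends with the edge $E\alpha$, where $E=\varepsilon_i^*(x)$. That side begins with edges $\bar a_g((g-1)\alpha+g\alpha')$.

By [BDKT, Def. 3.4(i)], the numbers
$$
u_g=\sum_{l<g}l(a_l-\bar a_{l+1}),\qquad v_g=\sum_{l<g}l(\bar a_l-a_{l+1})
$$
satisfy $\min(u_g,v_g)=0$. Comparing the coefficients of $\alpha'$ on the two sides gives $v_g\le0$ for $g\gg0$. Hence $v_g=0$ for $g\gg0$, the second side has no further edges, and $E=u_g$ for $g\gg0$. Substituting $\bar a_l=a_{l+1}+(v_{l+1}-v_l)/l$ and summing by parts gives
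$$
E-L_{0,g}(x^\alpha)=u_g+\frac{g}{g+1}v_{g+1}+\sum_{l\ge g+2}\frac{v_l}{l(l-1)}\ \ge0.
$$
Equality holds at the last $g$ with $v_g>0$, or at $g=1$ if there is none. ∎

### 4.2. An involution in type $A_1^{(1)}$

For $0\le p\le s$ and $c'\in\mathcal S$, define $c=G_{s,p}(c')\in\mathcal S$ by the carrier rule familiar from box-ball systems:
$$
p_0=p,\qquad p_{k+1}=\min(c'_k,\,s-p_k),\qquad c_k=c'_k+p_k-p_{k+1}.\tag{4.2}
$$
One checks that $p_k=\min(c_k,s-p_{k+1})$. Since $p_k=0$ for $k\gg0$, the sequence $c$ determines $p$ and $c'$.

For $\mathbf m=(m_1,\dots,m_d)$ and $\mathbf p\in\prod_j\{0,\dots,m_j\}$, put
$$
\Gamma_{\mathbf m}(\mathbf p)=G_{m_1,p^{(1)}}\cdots G_{m_d,p^{(d)}}(0).
$$
The map $\Gamma_{\mathbf m}$ is injective, and the entries of $\Gamma_{\mathbf m}(\mathbf p)$ sum to $\sum_jp^{(j)}$. On its image define the involution
$$
\omega_{\mathbf m}\bigl(\Gamma_{\mathbf m}(\mathbf p)\bigr)=\Gamma_{\mathbf m}(\mathbf m-\mathbf p).
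$$
By (3.1), these two sequences are the data of one element of the $A_1^{(1)}$-crystal $\bigotimes_jB^{1,m_j}$, along $(1,0,1,\dots)$ and $(0,1,0,\dots)$ respectively. The factors of that product commute up to isomorphism, so $\omega_{\mathbf m}$ does not depend on the order of $\mathbf m$. Also $\omega_{\gamma\mathbf m}(\gamma c)=\gamma\,\omega_{\mathbf m}(c)$ for positive integers $\gamma$.

**Lemma 4.3.** *If $m_1\ge\dots\ge m_d$, then $\phi_k(\Gamma_{\mathbf m}(\mathbf p))\le m_{k+1}+\dots+m_d$.*

*Proof.* By induction on $d$, it suffices to prove for (4.2) that $\phi_k(c)\le\phi_k(c')+s$, and that $\phi_k(c)\le\phi_{k-1}(c')$ when $k\ge1$. With $g=j-k$,
$$
\Delta:=L_{k,j}(c)-L_{k,j}(c')=gp_{j-1}+p_j-(g-1)p_{j+1}.
$$
We use $p_l+p_{l+1}\le s$ and $p_{l+1}\le c'_l$.

Suppose $p_{j+1}=s-p_j$. Then $p_{j-1}\le p_{j+1}$, so $\Delta\le p_j+p_{j+1}\le\min(s,c'_{j-1}+c'_j)$. Thus $L_{k,j}(c)$ is at most $L_{k,j}(c')+s$, and at most $L_{k-1,j}(c')$ if $k\ge1$.

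Otherwise $p_{j+1}=c'_j$, and
$$
L_{k,j}(c)=gp_{j-1}+p_j+gc'_{j-1}+2\textstyle\sum_{l\ge j}c'_l.
$$
This is at most $L_{k-1,j-1}(c')$ if $k\ge1$, and at most $s+L_{k,j-1}(c')$ if $g\ge2$. If $g=1$, then $\Delta\le s$. ∎

### 4.3. Crossing a wall

Fix partitions $\xi=(\xi^{(i)})_{i\in I_0}$. Let $\alpha$ be the simple root of $C$ of type $i$, and put $C'=s_\alpha C$. Then $C\setminus\{\alpha\}=C'\setminus\{-\alpha\}$. By Lemma 4.1, we may define an injective partial map $\Omega_{C,\alpha}\colon\mathbf B_C\to\mathbf B_{C'}$ by
$$
(\Omega_{C,\alpha}x)^\circ=x^\circ,\qquad(\Omega_{C,\alpha}x)^{-\alpha}=\omega_{\xi^{(i)}}(x^\alpha).\tag{4.3}
$$

We say that a finite connected regular crystal has *shape* $(r,s)$ if its weights lie in $s\varpi_r-Q^+$ and each weight $s\varpi_r-k\alpha_r$ with $0\le k\le s$ occurs exactly once.

Let $B=K_1\otimes\cdots\otimes K_N$, where $K_j$ has shape $(r_j,m_j)$. Let $\xi^{(i)}$ consist of the $m_j$ with $r_j=i$. Put $\lambda^j=m_j\varpi_{r_j}$ and $\lambda=\sum_j\lambda^j$. Weight multiplicities are $W$-invariant, so the weights of $K_j$ lie in $\lambda^j_C-\mathbb NC$ for every chamber $C$.

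Call $b\in B$ *$C$-complete* if $w\,\mathrm{wt}(b\cdot w)=\lambda_C$ for some $w\in\hat W_C$. By (3.2), all coordinates of $\pi_C(b)$ after $w$ then vanish.

**Lemma 4.4.** *If $b$ is $C$-complete, then $b$ is $C'$-complete and $\pi_{C'}(b)=\Omega_{C,\alpha}\pi_C(b)$.*

*Proof.* Choose $w\in\hat W_{C\setminus\{\alpha\}}$ large for both $\pi_C(b)$ and $\pi_{C'}(b)$. The two bodies agree, since both are given by the datum of $b$ along $w$.

For $y\ge w$ in $\hat W_C$, write $b\cdot y=b_1\otimes\cdots\otimes b_N$. Completeness and (3.2) give $y\,\mathrm{wt}(b\cdot y)\in\lambda_C-\mathbb N\alpha$. Since $\alpha$ is simple in $C$,
$$
y\,\mathrm{wt}(b_j)=\lambda^j_C-p^{(j)}\alpha,\qquad 0\le p^{(j)}\le \bar m_j:=\delta_{r_j,i}\,m_j.
$$
Consider a step from $y$ to $ys_l>y$ in $\hat W_C$, with root $\beta=y\alpha_l$.

If $\bar\beta\ne\alpha$, then every $\varepsilon_l(b_j)$ vanishes for weight reasons. So $f_l^{\max}$ acts on each factor separately, and no $p^{(j)}$ changes.

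If $\bar\beta=\alpha$, the multiplicity one condition gives $\varepsilon_l(b_j)=p^{(j)}$ and $\varphi_l(b_j)=\bar m_j-p^{(j)}$. After the step, the new $p^{(j)}$ is $\varphi_l$ of the new $j$-th factor. By (3.1), this is one step of (4.2), with $s=\bar m_j$ and $c'_k=\varepsilon_l(b_{j+1}\otimes\cdots\otimes b_N)$. Factors with $\bar m_j=0$ have no effect.

Hence $\pi_C(b)^\alpha=\Gamma_{\bar{\mathbf m}}(\mathbf p)$, where $\mathbf p$ is taken at $y=w$. Now
$$
\lambda^j_C-p^{(j)}\alpha=\lambda^j_{C'}-(\bar m_j-p^{(j)})(-\alpha).
$$
The same computation, starting from $w$ in $\hat W_{C'}$, gives $\pi_{C'}(b)^{-\alpha}=\Gamma_{\bar{\mathbf m}}(\bar{\mathbf m}-\mathbf p)$. Its entries sum to $\sum_j(\bar m_j-p^{(j)})$, so $b$ is $C'$-complete by (3.2). ∎

**Proposition 4.5.** *Every $b\in B$ is $C$-complete for every $C$. The crystal $B$ is connected, each $\pi_C$ is injective, and $\pi(B)\subseteq\mathbf B^\xi$.*

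*Proof.* By Lemma 4.4, completeness does not depend on the chamber.

First let $N=1$. The element of weight $\lambda$ is complete. Choosing $C\ni\bar\alpha_i$ shows that a nonzero $e_ib$ is complete exactly when $b$ is. Connectedness gives the claim.

For $b\otimes b'$, argue by induction on $N$. Choose $w$ witnessing the $C$-completeness of $b'$. Then $(b\otimes b')\cdot w=b''\otimes(b'\cdot w)$ for some $b''$. Choose $y$ witnessing the $w^{-1}C$-completeness of $b''$. The datum of $b'\cdot w$ along $y$ is zero, so (2.1) and (3.1) give
$$
(b\otimes b')\cdot wy=(b''\cdot y)\otimes(b'\cdot wy).
$$
Thus $b\otimes b'$ is complete.

For large $w\in\hat W_C$, every $b\cdot w$ is therefore the unique element of weight $w^{-1}\lambda_C$. So $B$ is connected. An element $b$ is determined by $f_i^{\max}b$ and $\varepsilon_i(b)$, so $\pi_C$ is injective. The last assertion follows from Lemma 4.4, Lemma 4.3 and Proposition 4.2. ∎

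## 5. Uniform construction of tensor products

### 5.1. Kirillov–Reshetikhin crystals

As in [JS], KR crystals come from crystal pseudobases, that is, crystal bases up to sign. We prove the following in Section 7, independently of the other sections.

**Proposition 5.1.** *The module $W^{r,s}$ has a crystal pseudobase, whose crystal $B^{r,s}$ has shape $(r,s)$.*

### 5.2. The construction

Let $\mathbf B^\xi$ be the set (1.1), and put $\lambda=\sum_i|\xi^{(i)}|\varpi_i$. By Proposition 4.2, $\mathbf B^\xi$ is defined by linear inequalities on the faces:
$$
L_{k,j}(x^{\alpha_i})\le\xi^{(i)}_{k+1}+\xi^{(i)}_{k+2}+\cdots\qquad(i\in I_0,\ 0\le k<j).\tag{5.1}
$$

Choose a sequence of adjacent chambers from $\Phi^+$ to a chamber containing $-\Theta$. Let $\Omega$ be the composite of the maps (4.3) along it. We define a crystal graph $\hat{\mathbf B}^\xi$ on $\mathbf B^\xi$ as follows.

- The weight of $x$ is $\lambda+\mathrm{wt}(x)$ modulo $\delta$.
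- For $i\in I_0$, there is an $i$-arrow $x\to x'$ if $f_ix=x'$ in $B(\infty)$.
- There is a $0$-arrow $x\to x'$ if $f_0\Omega x=\Omega x'$ in $B(\infty)$.

**Theorem 5.2.** *Let $r_1,\dots,r_N\in I_0$ and $m_1,\dots,m_N\ge1$ be arbitrary. Let $\xi^{(i)}$ be the partition formed by the $m_j$ with $r_j=i$. Then $\Omega$ is defined on all of $\mathbf B^\xi$, the graph $\hat{\mathbf B}^\xi$ does not depend on the chosen chambers, and*
$$
\pi\colon B^{r_1,m_1}\otimes\cdots\otimes B^{r_N,m_N}\longrightarrow\hat{\mathbf B}^\xi
$$
*is an isomorphism of $U_q'(\hat{\mathfrak g})$-crystals.*

**Remark 5.3.** Put $t=t_{r_1}\cdots t_{r_N}$. For $x\in\mathbf B^\xi$, all faces of $x\cdot t$ vanish by (4.1) and (5.1). So every $\varepsilon_i^*(x\cdot t)$ vanishes, and $x\cdot t=u_\infty$. Hence $\mathbf B^\xi\subseteq\mathbf B(t)\cong\mathbb N^{\ell(t)}$. If the nodes $r_j$ are distinct, then
$$
\mathbf B^\xi=\{x\in\mathbf B(t)\mid\varepsilon^*_{r_j}(x)\le m_j\text{ for all }j\}.
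$$
For one special node $r$, the set $N(t_r)$ consists of the roots in $\Phi^+$ that involve $\alpha_r$. We then obtain the set $\mathbf B^{J,s}$ of [JS], with the same classical arrows. Since $B(s\varpi_r)$ has no nontrivial automorphism, the $0$-arrows agree as well.

**Example 5.4.** In type $A_1^{(1)}$ with $\xi=(2,1)$, the set $\mathbf B^\xi$ consists of the pairs $c_0c_1$ with $c_0+2c_1\le3$ and $c_1\le1$. The involution $\omega_\xi$ is $00\leftrightarrow30$, $10\leftrightarrow11$, $20\leftrightarrow01$. The operator $f_1$ raises $c_0$, and $f_0=\omega_\xi f_1\omega_\xi$. The $0$-strings are $30\to11\to01\to00$ and $20\to10$.

### 5.3. Proof of Theorem 5.2: simply-laced types

Let $B$ be the tensor product. In every type, Proposition 4.5, Lemma 4.4, (3.2) and (3.4) show that $\pi$ is injective, preserves weights, and identifies the arrows of $B$ with the stated arrows on $\pi(B)\subseteq\mathbf B^\xi$. Only surjectivity remains.

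In this subsection $\hat{\mathfrak g}$ is of untwisted type $ADE$, including $A_1^{(1)}$.

**Lemma 5.5.** *Let $x\in\mathbf B^\xi$, $s=\xi^{(r)}_1$ and $\zeta=\lambda-s\Lambda_0$. Then $(x,\zeta)$ is good along every reduced word of $t_r$.*

*Proof.* Let $w^+\in\hat W$ have the same inversion set as $t_rw_0$, namely
$$
N(w^+)=\{\alpha+k\delta\mid\alpha\in\Phi^+,\ 0\le k\le(\varpi_r,\alpha)\}.
$$
We prove $\mu_{\mathbf i}(\beta)\le\langle\zeta,\beta^\vee\rangle$ for all reduced words $\mathbf i$ of $w^+$, by induction on the height of $\bar\beta$.

Apply Lemma 3.1(2) with a varying weight. It shows that a braid move preserves $\mu_{\mathbf i}(\beta)$ unless $\beta=\beta'+\beta''$ is the middle root of a three-term move. In that case it gives $\mu_{\mathbf i}(\beta)\le\mu_{\mathbf i}(\beta')+\mu_{\mathbf i}(\beta'')$.

If $\bar\beta$ is simple, then $\beta$ is $\alpha_j$ or $\alpha_r+\delta$, and it is never a middle root. So (1.1) gives
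$$
\mu_{\mathbf i}(\alpha_j)=\varepsilon_j^*(x)\le\lambda_j,\qquad \mu_{\mathbf i}(\alpha_r+\delta)=\varepsilon_r^*(x\cdot t_r)\le\lambda_r-s,
$$
as required.

Otherwise write $\beta=\alpha+k\delta$ and $\alpha=\gamma'+\gamma''$ with $\gamma',\gamma''\in\Phi^+$. It suffices to show that $\beta$ is the middle root of some move. Indeed, we can then follow braid moves from $\mathbf i$ up to the first such move and use induction.

Regard a root $\gamma+l\delta$ as the affine function $v\mapsto l-(v,\gamma)$. The alcoves of the elements $y\le w^+$ are those in the open region
$$
\mathcal R=\{v\mid -1<(v,\gamma)<(\varpi_r,\gamma)+1\text{ for all }\gamma\in\Phi^+\}.
$$
Choose $v_0$ on the segment $[0,\varpi_r]$ with $(v_0,\alpha)=k$. Since $(\gamma'-\gamma'',\gamma')=3$, there is $|\eta|\le1/6$ such that $v=v_0+\eta(\gamma'-\gamma'')$ has $(v,\gamma')\in\mathbb Z$. Then $v\in\mathcal R$ and $(v,\alpha)=k$.

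Let $\beta',\beta''$ be the roots over $\gamma',\gamma''$ that vanish at $v$. They lie in $N(w^+)$, and $\beta=\beta'+\beta''$. Near $v$, either of them can be negative while the other is positive. So they occur in both orders among the reduced words of $w^+$. A move that reverses their order has middle root $\beta$. ∎

We use two known facts, with characters taken modulo $\delta$. By a *Demazure set* we mean a direct sum of Demazure subcrystals of lowest weight crystals. Put
$$
\mathcal E_iX=\bigcup_{a\ge0}e_i^aX\setminus\{0\},\qquad D_i=(1-e^{\alpha_i})^{-1}(1-e^{\alpha_i}s_i).
$$

**(D1)** If $X$ is a Demazure set, then so are $X\otimes u_{-\Lambda_0}$, $\mathcal E_iX$ and the twist $\tau X$ by a diagram automorphism. Moreover $\operatorname{ch}\mathcal E_iX=D_i\operatorname{ch}X$ [Kas93, LLM, Jos].

**(D2)** If $t_r=s_{i_1}\cdots s_{i_\ell}\tau$ is reduced, then $D_{i_1}\cdots D_{i_\ell}\tau(e^{-s\Lambda_0})=e^{-s\Lambda_0}\operatorname{ch}W^{r,s}$. This holds because the graded limit of $W^{r,s}$ is a Demazure module [FL, Sec. 3.2], [Nao17].

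**Lemma 5.6.** *Let $k\ge0$ be at least every part of $\xi$. There are a Demazure set $X(\xi,k)$ of character $e^{-k\Lambda_0}\operatorname{ch}B$ and an injection $\iota\colon\mathbf B^\xi\to X(\xi,k)$ with $\iota(x)\equiv[x,\lambda-k\Lambda_0]$.*

*Proof.* We use induction on $N$. By (3.3) and (D1), tensoring with $u_{-\Lambda_0}$ passes from $k$ to $k+1$. For $N=k=0$ we have $\mathbf B^\xi=\{u_\infty\}$ and take the trivial crystal.

So assume that $k=s=\xi^{(r)}_1$ is the largest part. Let $\xi',\lambda',B',\iota'$ belong to the product with this factor removed. Write $t_r=w\tau$ with $w=s_{i_1}\cdots s_{i_\ell}$ reduced, and set
$$
X(\xi,s)=\mathcal E_{i_1}\cdots\mathcal E_{i_\ell}\,\tau X(\xi',s).
$$
The level zero character $\operatorname{ch}B'$ is $W$-invariant, so multiplication by it commutes with $\tau$ and every $D_i$. By (D1) and (D2), $X(\xi,s)$ has the required character.

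Let $x\in\mathbf B^\xi$. Then $x'=x\cdot t_r$ lies in $\mathbf B^{\xi'}$ by (4.1) and (5.1). Also $t_r^{-1}(\lambda-s\Lambda_0)=\lambda'-s\Lambda_0$ modulo $\delta$. Lemmas 5.5 and 3.1 give
$$
[x,\lambda-s\Lambda_0]\cdot w\equiv\tau[x',\lambda'-s\Lambda_0]\equiv\tau\iota'(x').
$$
Let $\iota(x)$ be the image of $[x,\lambda-s\Lambda_0]$ under this isomorphism of components. Then $\iota(x)\cdot w=\tau\iota'(x')$, so $\iota(x)$ lies in $X(\xi,s)$ and determines $x'$. By Lemma 3.1, its datum along $w$ gives the first $\ell$ coordinates of $x$. Hence $\iota$ is injective. ∎

Lemma 5.6 gives $|\mathbf B^\xi|\le|B|$. This proves Theorem 5.2 in simply-laced types.

### 5.4. Proof of Theorem 5.2: folding

We use the foldings of [OSS]:
$$
C_n^{(1)},D_{n+1}^{(2)}\subset A_{2n-1}^{(1)};\quad B_n^{(1)},A_{2n-1}^{(2)}\subset D_{n+1}^{(1)};\quad F_4^{(1)},E_6^{(2)}\subset E_6^{(1)};\quad G_2^{(1)},D_4^{(3)}\subset D_4^{(1)}.
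$$
A tilde marks objects of the simply-laced algebra. Each $i\in I$ is an orbit of mutually nonadjacent nodes under an automorphism $\sigma$ that fixes $0$. The scaling factor $\gamma_i$ is the order of $\sigma$ if $\hat{\mathfrak g}$ is untwisted and $\alpha_i$ is long, and it is $1$ otherwise. Weights are embedded by $\Lambda_i\mapsto\gamma_i\sum_{j\in i}\tilde\Lambda_j$.

The map $s_i\mapsto\prod_{j\in i}\tilde s_j$ identifies $\hat W$ with the $\sigma$-fixed subgroup and lifts reduced words to reduced words. Real roots correspond bijectively to $\sigma$-orbits of real roots, by $w\alpha_i\leftrightarrow\{w\tilde\alpha_j\}_{j\in i}$.

By [Kas96], there is an injection $x\mapsto\tilde x$ of the crystals $B(\infty)$ under which
$$
e_i\mapsto\prod_{j\in i}\tilde e_j^{\gamma_i},\qquad f_i\mapsto\prod_{j\in i}\tilde f_j^{\gamma_i},\qquad\tilde\varepsilon_j=\gamma_i\varepsilon_i,\qquad\tilde\varphi_j=\gamma_i\varphi_i\quad(j\in i).\tag{5.2}
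$$
The same holds for the star structure; see also [JS, Sec. 6]. So this map intertwines the Saito reflections. On Lusztig data it replaces $c_k$ by $\gamma_{i_k}c_k$, repeated over the orbit $i_k$.

Let $C=y\Phi^+$ and $\alpha=y\alpha_i$, and put $\tilde C=y\tilde\Phi^+$ and $\Sigma=\{y\tilde\alpha_j\}_{j\in i}$. For $x\in\mathbf B_C$, a lifted word shows that the $\Sigma$-body of $\tilde x$ is the lift of $x^\circ$, and that every face of $\tilde x$ at $\Sigma$ equals $\gamma_ix^\alpha$.

Put $\tilde\xi^{(j)}=\gamma_i\xi^{(i)}$ for $j\in i$, and let $\tilde B$ be a corresponding tensor product. By (5.1), $x\in\mathbf B^\xi$ implies $\tilde x\in\tilde{\mathbf B}^{\tilde\xi}$. By the simply-laced case, each $b\in B$ therefore has a unique $\tilde b\in\tilde B$ with $\pi(\tilde b)=\widetilde{\pi(b)}$.

Crossing the wall $\alpha$ lifts to crossing the walls of $\Sigma$ one after another. Lemma 4.4 and the homogeneity of $\omega$ then give $\pi_{\tilde C}(\tilde b)=\widetilde{\pi_C(b)}$ for every $C$. The weights of $b$ and $\tilde b$ correspond by completeness. Taking $C\ni\bar\alpha_i$ in (3.4), we conclude that $b\mapsto\tilde b$ satisfies (5.2) for all $i\in I$.

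Now let $x\in\mathbf B^\xi$, and write $\tilde x=\pi(z)$ with $z\in\tilde B$. Take a reduced word of a large translation $w\in\hat W_{\Phi^+}$, and let $(c_k)$ be the Lusztig datum of $x$. We show by descending induction that each $z\cdot w_k$ lies in the image of $B$. The element $z\cdot w$ has the top weight, so it does.

Suppose $z\cdot w_k=\tilde b$, and put $i=i_k$. Then $z\cdot w_{k-1}$ is obtained from $\tilde b$ by the commuting operators $\tilde e_j$ with $j\in i$, and it has $\tilde\varepsilon_j=\gamma_ic_k$ for all these $j$. By (5.2), it is the image of $e_i^{\varepsilon_i(b)-c_k}b$.

Thus $z=\tilde b$ for some $b\in B$, and $\pi(b)=x$. This completes the proof of Theorem 5.2. ∎

### 5.5. Type $A_{2n}^{(2)}$

Label the diagram so that $\alpha_0$ is the longest simple root. Fold $A_{2n-1}^{(1)}$ with $\gamma_0=2$ and all other $\gamma_i=1$. In this type, an embedding $B^{r,s}\to\tilde B^{r,s}\otimes\tilde B^{2n-r,s}$ satisfying (5.2) is known [OSS], [Oka13, Thm. 5.1], and such embeddings are compatible with tensor products [OSS]. So let each factor $B^{r,s}$ contribute a part $s$ to $\tilde\xi^{(r)}$ and another to $\tilde\xi^{(2n-r)}$.

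**Theorem 5.7.** *In type $A_{2n}^{(2)}$, the tensor product is isomorphic to $\{x\in B(\infty)\mid\tilde x\in\tilde{\mathbf B}^{\tilde\xi}\}$, with the operators (5.2) computed in the simply-laced model.*

*Proof.* Let $w$ be a large $\sigma$-fixed translation whose inversion set lies over $\tilde\Phi^+$. By (5.2), the datum of $\tilde b$ along a lifted word of $w$ is the lift of the datum of $b$. So $\pi(\tilde b)$ has the form $\tilde x$. The converse is the descending induction at the end of Section 5.4. ∎

## 6. Consequences

In this section we again exclude type $A_{2n}^{(2)}$.

**Corollary 6.1.** *The virtual crystal conjecture of [OSS] holds: there is an embedding $B^{r,s}\to\bigotimes_{j\in r}\tilde B^{j,\gamma_rs}$ that satisfies (5.2) and preserves the element of top weight.*

*Proof.* This is the map $b\mapsto\tilde b$ of Section 5.4. ∎

**Corollary 6.2.** *Every crystal of shape $(r,s)$ is isomorphic to $B^{r,s}$. In particular, all crystal pseudobases of $W^{r,s}$ have the same crystal.*

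*Proof.* By Proposition 4.5, Lemma 4.4 and (3.4), $\pi$ embeds such a crystal as a union of components of $\hat{\mathbf B}^\xi\cong B^{r,s}$, which is connected. For the second claim, apply this to the component of the top element and compare cardinalities. ∎

Let $B_1,B_2$ be tensor products of KR crystals, and let $R\colon B_1\otimes B_2\to B_2\otimes B_1$ be the combinatorial $R$-matrix. We normalize the local energy $H$ as follows. It vanishes on the element of top weight and is constant along classical arrows. The difference $H(f_0b)-H(b)$ is $1$ if $f_0$ acts on the left factor of both $b$ and $Rb$, is $-1$ if it acts on the right factor of both, and is $0$ otherwise. Let $D(b)$ be the coefficient of $\alpha_0$ in $-\mathrm{wt}\,\pi(b)$. This is a linear function of the Lusztig datum.

**Corollary 6.3.** *We have $\pi\circ R=\pi$. If $R(b_1\otimes b_2)=b_2'\otimes b_1'$, then*
$$
H(b_1\otimes b_2)=D(b_1\otimes b_2)-D(b_2)-D(b_1').
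$$

*Proof.* Both products have the same connected model, and its top weight occurs once. This gives the first claim.

Let $t\in\hat W_{\Phi^+}$ be a large translation, and write $t\nu=\nu+\kappa(\nu)\delta$ for $\nu$ of level zero. Let $n(b)$ count the operators $f_0$ used to compute $b\cdot t$. Keeping track of $\delta$ in (3.2) gives $n(b)=\kappa(\lambda)-D(b)$.

For $b=b_1\otimes b_2$, formula (3.1) shows that exactly $n(b_2)$ of these operators act on the right factor of $b$, and exactly $n(b_1')$ act on the right factor of $Rb$. Hence
$$
0=H(b\cdot t)=H(b)+n(b)-n(b_2)-n(b_1').
$$
The terms involving the linear function $\kappa$ cancel. ∎

## 7. Proof of Proposition 5.1

Let $U=U_q'(\hat{\mathfrak g})$, with generators $E_i,F_i,K_i$ and integral form $U_{\mathbb Z}$. Let $\psi$ be the anti-involution with
$$
\psi(K_i)=K_i,\qquad\psi(E_i)=q_i^{-1}K_i^{-1}F_i,\qquad\psi(F_i)=q_i^{-1}K_iE_i.
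$$
A bilinear form is *invariant* if $(Xv,v')=(v,\psi(X)v')$. Products of invariant forms are invariant [KMN]. Let $M_a$ be the twist of a module $M$ by $E_0\mapsto aE_0$ and $F_0\mapsto a^{-1}F_0$. Duality with respect to $\psi$ inverts $a$. We use the following facts.

**(M1)** The module $V=W^{r,1}$ has a global basis and an invariant symmetric form that is positive definite for small $q>0$ [Kas02, Nak]; see [OS, Sec. 3].

**(M2)** For a positive power $p$ of $q$ depending only on $r$, the module $W^{r,s}$ is the simple subquotient of $V_{p^{s-1}}\otimes V_{p^{s-3}}\otimes\cdots\otimes V_{p^{1-s}}$ that contains the top weight. Such subquotients depend only on the multiset of spectral parameters. The weights of $W^{r,s}$ satisfy the conditions for shape $(r,s)$ [OS, Her06, Her10].

**(M3)** Let $q\in(0,1)$ be transcendental. Then $W^{r,s+1}\otimes W^{r,s-1}$ is simple, and so is $M(a)=W^{r,s}_a\otimes W^{r,s}_{a^{-1}}$ for real $a$ with $p<a\le1$. The first module is a simple term of the $T$-system, and the $q$-character of the second has only one dominant monomial by right-negativity [Her06, Her10]; see also [KKOP, Sec. 4].

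By (M1) and (M2), $W^{r,s}$ is self-dual. So it has a unique nondegenerate invariant symmetric form with $(v,v)=1$ on a top vector $v$. The value $(Xv,Yv)$ is the top matrix coefficient of $\psi(X)Y$. It can be computed in the tensor product of (M2), so it lies in $\mathbb Z[q^{\pm1}]$ for $X,Y\in U_{\mathbb Z}$.

*Step 1: positivity.* We adapt the complementary series argument for the unitarity of Speh representations; compare [Tad]. Fix a small transcendental $q>0$, and assume that the forms on $W^{r,s}$ and $W^{r,s-1}$ are positive definite.

For $p<a\le1$, the simple module $M(a)$ is isomorphic to its dual $M(a^{-1})$. Its normalized form is nondegenerate. It is continuous in $a$, since it is given by the top matrix coefficient, and it is positive definite at $a=1$. So it is positive definite on the whole interval.

Letting $a\to p$ shows that the form on the top simple subquotient of $M(p)$ is positive semidefinite. That subquotient is $W^{r,s+1}\otimes W^{r,s-1}$, by (M2) and (M3). Hence the nondegenerate form on $W^{r,s+1}$ is positive definite. Induction gives positivity for all $s$.

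*Step 2: the lattice.* This step follows [KMN]. Put $M=W^{r,s}$ and $\lambda=s\varpi_r$. Let $A\subset\mathbb Q(q)$ be the local ring at $q=0$. By Step 1, $L=\{x\mid(x,x)\in A\}$ is an $A$-lattice, and $\mathcal H=L/qL$ has a positive definite form.

The decomposition of $M$ into the spaces $F_i^{(k)}\{x\mid E_ix=0,\ K_ix=q_i^nx\}$ is orthogonal. For such $x$,
$$
(F_i^{(k)}x,F_i^{(k)}x)=q_i^{k(n-k)}\begin{bmatrix}n\\k\end{bmatrix}_i(x,x).\tag{7.1}
$$
The factor lies in $1+qA$. So the Kashiwara operators preserve $L$, and on $\mathcal H$ they are mutually adjoint and do not increase norms.

On each weight space they act by elements of $U_{\mathbb Z}$ with quantum integers inverted, and quantum integers are units in $\mathbb Z((q))$. So the vectors of $\mathcal H$ obtained from $v$ by Kashiwara operators have integer inner products and norm at most $1$. Up to sign, the nonzero ones form an orthonormal basis of a stable subspace $\mathcal H_0$. We will show that $\mathcal H_0=\mathcal H$.

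*Step 3: a braid operator.* Lusztig's operator $T_i=T'_{i,1}$ acts by
$$
T_iF_i^{(k)}x=(-1)^kq_i^{k(n-k+1)}F_i^{(n-k)}x
$$
[Lus, Prop. 5.2.2]. By (7.1), it does not increase norms on any module with a positive definite invariant form, for $0<q<1$. It preserves $L$, and it acts as $f_i^{\max}$ on the kernel of $e_i$ in $\mathcal H$.

Take a translation $t\in\hat W$ with $t\nu=\nu+\kappa(\nu)\delta$ on level zero weights and $\kappa(\alpha_j)>0$ for all $j\in I_0$. Put $T=T_{i_\ell}\cdots T_{i_1}$ for a reduced word of $t$. Then $T$ preserves each weight space $M_\nu$ and acts by $\pm1$ on $M_\lambda$. Twisting by $a$ multiplies $T|_{M_\nu}$ by $a^{-\kappa(\nu)}$.

On a tensor product, $T_i$ differs from $T_i\otimes T_i$ by a unipotent quasi-$R$-matrix [Lus, Prop. 5.3.4]. Since $N(t)$ lies over $\Phi^+$, the operator $T$ on $M(a)$ is triangular with respect to the weight of the first factor, with diagonal part $T\otimes T$.

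So an eigenvalue $\chi$ of $T$ on $M_\nu$ gives an eigenvalue of $T$ on $M(a)$ of absolute value $|\chi|\,a^{-\kappa(\lambda-\nu)}$. By Step 1 this is at most $1$ for $p<a\le1$. Hence $|\chi|\le p^{\kappa(\lambda-\nu)}$. Letting $q\to0$ in the characteristic polynomial shows that $T$ is nilpotent on $\mathcal H_\nu$ for $\nu\ne\lambda$.

*Step 4: conclusion.* The orthogonal complement $\mathcal H_1$ of $\mathcal H_0$ is stable under the Kashiwara operators. Suppose it is nonzero, and choose a dominant weight $\nu$ of $\mathcal H_1$ of maximal length.

For each $k$ we have $\langle w_{k-1}^{-1}\nu,\alpha_{i_k}^\vee\rangle=\langle\nu,\beta_k^\vee\rangle\ge0$. By maximality, $e_{i_k}$ kills the weight space of $\mathcal H_1$ of weight $w_{k-1}^{-1}\nu$. So $T$ is injective on $(\mathcal H_1)_\nu$ and preserves it. Step 3 forces $\nu=\lambda$, which is impossible because $\mathcal H_\lambda\subseteq\mathcal H_0$.

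Thus $\mathcal H_0=\mathcal H$, and we have a crystal pseudobase with connected crystal. The crystal of a pseudobase of an integrable module is regular [KMN, Sec. 2], so by (M2) it has shape $(r,s)$. ∎

## References

[BDKT] P. Baumann, T. Dunlap, J. Kamnitzer, P. Tingley, *Rank 2 affine MV polytopes*, Represent. Theory 17 (2013).

[BKT] P. Baumann, J. Kamnitzer, P. Tingley, *Affine Mirković–Vilonen polytopes*, Publ. Math. IHÉS 120 (2014).

[BS] R. Biswal, T. Scrimshaw, *Existence of Kirillov–Reshetikhin crystals for multiplicity-free nodes*, Publ. RIMS 56 (2020).

[CV] V. Chari, R. Venkatesh, *Demazure modules, fusion products and Q-systems*, Comm. Math. Phys. 333 (2015).

[FL] G. Fourier, P. Littelmann, *Weyl modules, Demazure modules, KR-modules, crystals, fusion products and limit constructions*, Adv. Math. 211 (2007).

[FOS] G. Fourier, M. Okado, A. Schilling, *Kirillov–Reshetikhin crystals for nonexceptional types*, Adv. Math. 222 (2009).

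[HKOTT] G. Hatayama, A. Kuniba, M. Okado, T. Takagi, Z. Tsuboi, *Paths, crystals and fermionic formulae*, Prog. Math. Phys. 23 (2002).

[Her06] D. Hernandez, *The Kirillov–Reshetikhin conjecture and solutions of T-systems*, J. Reine Angew. Math. 596 (2006).

[Her10] D. Hernandez, *Kirillov–Reshetikhin conjecture: the general case*, IMRN (2010).

[Jan] I.-S. Jang, *A combinatorial realization of Kirillov–Reshetikhin crystals for type E arising from translations*, Algebr. Represent. Theory 25 (2022).

[JK] I.-S. Jang, J.-H. Kwon, *Quantum nilpotent subalgebras of classical quantum groups and affine crystals*, J. Combin. Theory Ser. A 168 (2019).

[JS] I.-S. Jang, T. Scrimshaw, *Special Kirillov–Reshetikhin crystals*, arXiv:2608.27949.

[Jos] A. Joseph, *A decomposition theorem for Demazure crystals*, J. Algebra 265 (2003).

[Kam] J. Kamnitzer, *The crystal structure on the set of Mirković–Vilonen polytopes*, Adv. Math. 215 (2007).

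[KMN] S.-J. Kang, M. Kashiwara, K. Misra, T. Miwa, T. Nakashima, A. Nakayashiki, *Perfect crystals of quantum affine Lie algebras*, Duke Math. J. 68 (1992).

[Kas93] M. Kashiwara, *The crystal base and Littelmann's refined Demazure character formula*, Duke Math. J. 71 (1993).

[Kas94] M. Kashiwara, *Crystal bases of modified quantized enveloping algebra*, Duke Math. J. 73 (1994).

[Kas96] M. Kashiwara, *Similarity of crystal bases*, Contemp. Math. 194 (1996).

[Kas02] M. Kashiwara, *On level-zero representations of quantized affine algebras*, Duke Math. J. 112 (2002).

[KKOP] M. Kashiwara, M. Kim, S.-j. Oh, E. Park, *Monoidal categorification and quantum affine algebras II*, Invent. Math. 236 (2024).

[Kim] Y. Kimura, *Quantum unipotent subgroup and dual canonical basis*, Kyoto J. Math. 52 (2012).

[Kwo] J.-H. Kwon, *RSK correspondence and classically irreducible Kirillov–Reshetikhin crystals*, J. Combin. Theory Ser. A 120 (2013).

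[LLM] V. Lakshmibai, P. Littelmann, P. Magyar, *Standard monomial theory for Bott–Samelson varieties*, Compos. Math. 130 (2002).

[LNSSS] C. Lenart, S. Naito, D. Sagaki, A. Schilling, M. Shimozono, *A uniform model for Kirillov–Reshetikhin crystals II*, IMRN (2017).

[Lus] G. Lusztig, *Introduction to quantum groups*, Birkhäuser, 1993.

[MG] S. Morier-Genoud, *Geometric lifting of the canonical basis and semitoric degenerations of Richardson varieties*, Trans. Amer. Math. Soc. 360 (2008).

[MT14] D. Muthiah, P. Tingley, *Affine PBW bases and MV polytopes in rank 2*, Selecta Math. 20 (2014).

[MT18] D. Muthiah, P. Tingley, *Affine PBW bases and affine MV polytopes*, Selecta Math. 24 (2018).

[Nak] H. Nakajima, *Extremal weight modules of quantum affine algebras*, Adv. Stud. Pure Math. 40 (2004).

[Nao12] K. Naoi, *Fusion products of Kirillov–Reshetikhin modules and the X=M conjecture*, Adv. Math. 231 (2012).

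[Nao17] K. Naoi, *Tensor products of Kirillov–Reshetikhin modules and fusion products*, IMRN (2017).

[Nao18] K. Naoi, *Existence of Kirillov–Reshetikhin crystals of type $G_2^{(1)}$ and $D_4^{(3)}$*, J. Algebra 512 (2018).

[NS] K. Naoi, T. Scrimshaw, *Existence of Kirillov–Reshetikhin crystals for near adjoint nodes in exceptional types*, J. Pure Appl. Algebra 225 (2021).

[Oka13] M. Okado, *Simplicity and similarity of Kirillov–Reshetikhin crystals*, Contemp. Math. 602 (2013).

[Oka26] M. Okado, *Decoration functions for affine geometric crystals associated to cominuscule representations*, arXiv:2612.08517.

[OS] M. Okado, A. Schilling, *Existence of Kirillov–Reshetikhin crystals for nonexceptional types*, Represent. Theory 12 (2008).

[OSS] M. Okado, A. Schilling, M. Shimozono, *Virtual crystals and Kleber's algorithm*, Comm. Math. Phys. 238 (2003).

[Sai] Y. Saito, *PBW basis of quantized universal enveloping algebras*, Publ. RIMS 30 (1994).

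[Tad] M. Tadić, *Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)*, Ann. Sci. ÉNS 19 (1986).

[TW] P. Tingley, B. Webster, *Mirković–Vilonen polytopes and Khovanov–Lauda–Rouquier algebras*, Compos. Math. 152 (2016).
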